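\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Link}{Link}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}

\begin{document}
\title{Sharp virtual nilpotence of local fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local and regional fundamental groups of an $n$-dimensional klt singularity have a normal nilpotent subgroup of index at most $n^{(1+o(1))n}$. For regional groups the constant $1$ in the exponent is optimal. The same holds for the smooth locus of a log Fano pair. For solvable groups the index is at most $n^{o(n)}$.
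\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $x\in (X,\Delta)$ be a complex algebraic klt singularity of dimension $n$. Its \emph{regional fundamental group} $\pi_1^{\rm reg}(X,\Delta,x)$ is the orbifold fundamental group of the log smooth part of a small neighborhood of $x$ (see \cite{BFMS}). It surjects onto $\pi_1(\Link(x\in X))$.

Tian and Xu \cite{TX} reduced the finiteness of $\pi_1(\Link(x\in X))$ to a statement on log Fano pairs, and Braun \cite{Braun} proved that all these groups are finite. Their orders are bounded in terms of the normalized volume \cite{XZ}, but not in terms of $n$ alone. By Braun, Filipazzi, Moraga and Svaldi \cite{BFMS}, they have normal abelian subgroups whose index depends only on $n$; see \cite{Moraga} for a recent variant. That bound comes from the boundedness of Fano varieties \cite{PS,Birkar} and is not explicit. For quotient singularities the optimal index is $(n+1)!$ when $n\ge 71$ \cite{Collins}. This suggests the following.

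\begin{conj}[Sharp Jordan bound]\label{conj}
The group $\pi_1^{\rm reg}(X,\Delta,x)$ has a normal abelian subgroup of index at most $n^{(1+o(1))n}$.
\end{conj}

We prove this with ``nilpotent'' in place of ``abelian''. Write $\Fit(G)$ for the largest normal nilpotent subgroup of a finite group $G$.

\begin{thm}\label{thm-local}
For every $\epsilon>0$ there is $n_0$ with the following property. Let $n\ge n_0$, and let $\pi$ be the regional fundamental group of an $n$-dimensional klt singularity, or the orbifold fundamental group of the log smooth locus of an $n$-dimensional log Fano pair. Then
$$|\pi:\Fit(\pi)|\le n^{(1+\epsilon)n}.$$
If $\pi$ is solvable, then $|\pi:\Fit(\pi)|\le n^{\epsilon n}$.
\end{thm}

The first bound is sharp. For large $n$, the quotients $\C^n/A_{n+1}$ and $\mathbb{P}^n/A_{n+2}$ have $\pi=A_{n+1}$ and $\pi=A_{n+2}$, which are simple of order $n^{(1+o(1))n}$. Passing to a quotient group gives the following bound, for which we do not claim sharpness.

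\begin{cor}
The group $\pi_1(\Link(x\in X))$ of an $n$-dimensional klt singularity has a normal nilpotent subgroup of index at most $n^{(1+o(1))n}$.
\end{cor}

We do not prove Conjecture \ref{conj}. The Sylow $p$-subgroups of $\Fit(\pi)$ are abelian for $p>n+1$, by \cite{JXu} and Section \ref{s-proof}. What remains open is the contribution of the primes $p\le n+1$.

Using Braun's theorem and a Koll\'ar component, we deduce Theorem \ref{thm-local} from a global statement.

\begin{thm}\label{thm-global}
The bounds of Theorem \ref{thm-local} hold for every finite subgroup $G\subset\Bir(X)$, where $X$ is rationally connected of dimension $n$.
\end{thm}

The geometric input is Proposition \ref{p-fibre}. It gives every Fano variety an equivariant fibration, with fibres of some dimension $r\ge1$, on which a multiple of $-K_X$ has Hilbert function between $k^r$ and $(Ck\log n)^r$. The upper bound prevents large representations from occurring in low degree. The lower bound forces a large group to act visibly in low degree. We play these against each other, separately for solvable groups, groups of Lie type and alternating groups. The non-solvable case uses the classification of finite simple groups. Boundedness of Fano varieties is not used.

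\begin{rem}
The induction on Mori fibre spaces follows Prokhorov and Shramov \cite{PS}. The closest effective results that we know of are those of Esser, Ji and Moraga \cite{EJM} and Koll\'ar and Zhuang \cite{KZ} on symmetric groups and abelian $p$-groups. Our fibration is modelled on the Seshadri fibrations of Hwang and Keum \cite{HK}, and on the lattice projections of Kannan and Lov\'asz \cite{KL}. Its construction borrows basis type divisors from \cite{FO}, bases adapted to two filtrations from \cite{AZ}, and minimal destabilizing centers from \cite{Zhuang}. Separation of Frobenius jets was introduced in \cite{MS}.
\end{rem}

\begin{convention}
Our birational terminology is that of \cite{Kol}. We put $\Lambda=\log(8n)$. The letters $c,C$ without subscripts denote positive absolute constants, which may change from line to line. The symbol $o(\cdot)$ refers to $n\to\infty$ and is uniform in the variety and the group.
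\end{convention}

\section{Preliminary}

\subsection{Finite groups}\label{ss-groups}
Call a finite group \emph{admissible} if it embeds in $\Bir(X)$ for some rationally connected $X$ of dimension $n$. Subgroups of admissible groups are admissible. So are quotients, since $G/N$ acts on $X/N$. By \cite[Section 3]{KZ},
\begin{equation}\label{e-rank}
\text{an admissible abelian $p$-group has rank at most $2n$.}
\end{equation}
Take $p=2$. An admissible product of non-abelian simple groups then has at most $2n$ factors. Since $A_m\supset(\mathbb{Z}/2)^{2\lfloor m/4\rfloor}$, the degrees of its alternating factors add up to at most $8n$.

An \emph{eigenspace} of a group means any non-zero subspace on which it acts by a character.

\begin{lem}\label{l-young}
Let $\lambda$ be an irreducible representation of $A_m$, with $m$ large, and let $\Omega\subset\{1,\dots,m\}$. Some subgroup of $\Alt(\Omega)$ of index at most $(C\log m)^m\dim\lambda$ has an eigenspace in $\lambda$ of dimension at least $4^{-m}(\dim\lambda)^{1-|\Omega|/m}$.
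\end{lem}

\begin{proof}
Consider first a Young diagram $\mu$ with $u$ boxes. Repeatedly delete its first row or first column, whichever is longer, and let $u_1,u_2,\dots$ be the lengths deleted. By Pieri's rule, the Young subgroup of type $(u_i)$ has an eigenvector in $\mu$. Hooks in the $i$-th line have length at most $2u_i$, so the hook formula gives $u!/\prod u_i!\le(2e)^u\dim\mu$. Restrict to $A_u$, conjugating by a transposition if necessary. We see that every irreducible representation $\mu$ of $A_u$ contains an eigenvector of a subgroup of index at most $C^u\dim\mu$.

Now take $b=\lfloor\log m\rfloor$ disjoint blocks of size $u=\lfloor m/b\rfloor$. The group $A_u$ has at most $2^u$ irreducible representations. Hence $\lambda$ has an $A_u^b$-isotypic component of dimension at least $2^{-m}\dim\lambda$, say of type $\bigotimes\mu_l$. Select the $b'=\min(b,\lfloor|\Omega|/u\rfloor)$ blocks with the smallest $\dim\mu_l$. After conjugation they lie in $\Omega$. The product of their dimensions is at most
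$$(\dim\lambda)^{b'/b}\le 2^m(\dim\lambda)^{|\Omega|/m}.$$
Apply the first paragraph to each selected block. Since $|\Alt(\Omega):A_u^{b'}|\le 2^b(b+1)^m u!\le(C\log m)^m$, the lemma follows.
\end{proof}

\subsection{Leading exponents}\label{ss-nu}
Let $F$ be a variety of dimension $r$, with a transcendence basis $z_1,\dots,z_r$ of $\C(F)$. Order $\N^r$ by total degree and then lexicographically. Let $V\ne0$ be a finite dimensional space of rational sections of a line bundle, and let $\C(V)$ be the field generated by their ratios. Expand the elements of $V$ in $z-z(x)$ at a general point $x$, and let $\nu(V)\subset\N^r$ be the set of their lowest exponents. Then:
\begin{enumerate}
\item $\nu$ preserves inclusions, $|\nu(V)|=\dim V$, and $\nu(V)+\nu(V')\subset\nu(VV')$;
\item the number of unit vectors in $\nu(V)$ is the transcendence degree of $\C(V)$;
\item $\nu(V)$ is \emph{down-closed}: with any point it contains all coordinatewise smaller points of $\N^r$.
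\end{enumerate}
For (3), note that $y\notin\nu(V)$ exactly when $\partial^y|_V$ is a $\C(F)$-linear combination of earlier derivatives. Such a relation can be differentiated.

A \emph{cube of side $k$} means a translate of $[0,k)^r$.

\section{A fibration on Fano varieties}

Let $G$ be a finite group and $f\colon X\to Z$ a $G$-equivariant projective surjection whose general fibre $X_z$ is a klt Fano variety of dimension $d$, with $1\le d\le n$. Put $L=-K_{X_z}$ and fix $\ell$ such that $\ell L$ is very ample. For a subvariety $F\subset X_z$ meeting the smooth locus, let $R_k(F)$ be the space of restrictions to $F$ of $H^0(X_z,kL)$.

\begin{prop}\label{p-fibre}
Put $\kappa=C\Lambda$ for a suitable absolute constant $C$, and let $J$ be any positive integer. There are an integer $t\ge1$ and a $G$-equivariant dominant rational map $X\dashrightarrow Y$ over $Z$, with irreducible general fibres of dimension $r\geq1$, such that on a very general fibre $F$ the spaces $S_k=R_{kt}(F)$ satisfy:
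\begin{enumerate}
\item $\dim S_k\ge k^r$ for all $k\geq1$, and $S_1$ defines a generically finite map;
\item for $1\le k\le J$, the set $\nu(S_k)$ is covered by $\kappa^r$ cubes of side $k$. In particular $\dim S_k\le(\kappa k)^r$.
\end{enumerate}
\end{prop}

\subsection{Sections from a log canonical center}

\begin{lem}\label{l-frob}
Let $X$ be a klt Fano variety of dimension $d$ and $L=-K_X$. Assume that for general $x\in X$ there is an effective $D\sim_{\mathbb{Q}}\tau L$ such that $(X,D)$ is lc at $x$ and has $\{x\}$ as an lc center. Let $X\dashrightarrow Y$ be dominant, with irreducible general fibre $F$ of dimension $r\ge1$. Then $\dim R_{k-1}(F)\ge(k/\tau-2)^r$ for all integers $k>2\tau$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction modulo $p$.}
Fix $k$ and a rational $\eta>0$. Define $X\dashrightarrow Y$ over a finitely generated ring $B_0$, and take $x$ generic over $B_0$. Write $D=\frac1{N'}{\rm div}(h)$. Choose integers $a,b,N$ with $b/N=\eta$ and $a/N$ slightly less than $1/N'$. Then $(h^a)^{1/N}$ is klt at $x$, and $(h^a\fm_x^b)^{1/N}$ is not. Define $x$ and $h$ over a finitely generated ring $B\supset B_0$.

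At general closed points of ${\rm Spec}\,B$, multiplier ideals reduce to test ideals \cite[Theorem 6.8]{HY}. By the description of test ideals in regular rings \cite{BMS}, for powers $q$ of the residue characteristic we get
\begin{equation}\label{e-test}
h^{a\lceil q/N\rceil}\notin\fm_x^{[q]}\quad(q\gg0),\qquad (h^a\fm_x^b)^{\lceil q/N\rceil}\subset\fm_x^{[q]}\quad(\text{all }q).
\end{equation}
Replace $X$ and $Y$ by their reductions at a general geometric closed point of ${\rm Spec}\,B_0$. Some component of the fibre of ${\rm Spec}\,B$ dominates $X$. Since \eqref{e-test} holds at a dense set of its closed points, it holds at its generic point. So we may assume that $x$ is an $\Omega$-valued point, for a field $\Omega$, lying over the generic point of $X$.

Let $E\subset K$ be the function fields of $Y$ and $X$. Using a rational canonical form, regard $R_i=H^0(X,iL)$ as a subspace of $K$. For $U\subset K$ put $\rho(U)=\dim_EEU$. Then $\rho(R_{k-1})$ is the dimension that we want to bound, and $\rho(R_i)$ is asymptotic to a positive multiple of $i^r$.

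\emph{Step 2: for $q\gg0$ and $v=\lceil(\tau+2\ell\eta)q\rceil$, the space $R_v$ spans $K$ over $K^q$.}
Choose local coordinates at $x$ from $R_\ell\otimes\Omega$. By \eqref{e-test}, the product of $h^{a\lceil q/N\rceil}$ with some monomial of degree less than $b\lceil q/N\rceil$ generates the socle of
$$\mathcal{O}_x/\fm_x^{[q]}=K\otimes_{K^q}\Omega .$$
Thus the image of $R_v\otimes\Omega$ contains the socle. A non-zero $K^q$-linear form on $K$ generates the dual $K$-module, so its base change to $\Omega$ is non-zero on the socle. Hence no such form vanishes on $R_v$.

\emph{Step 3: counting.}
Put $u=qk-1-2v$, which grows linearly with $q$ if $\eta$ is small. The trace ${\rm Tr}\colon K\to K$ of the $q$-th power Frobenius maps $R_{qk-1}=H^0(K_X+qkL)$ into $R_{k-1}=H^0(K_X+kL)$. Take a basis $e_1,\dots,e_{q^d}\in R_v$ of $K$ over $K^q$, with dual basis $e_i^*$. Every $g\in K$ equals $\sum{\rm Tr}(ge_i)^qe_i^*$. Applying this to $g\in R_uR_v$ gives
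\begin{equation}\label{e-trace}
\dim_{E^q}E^qR_uR_v\le q^d\rho(R_{k-1}).
\end{equation}

Let $(t_l)$ be a $p$-basis of $E$ and put $y_l=t_l\otimes1-1\otimes t_l$. Then $E\otimes_{E^q}K=K[y]/(y_l^q)_l$, where $K$ is the right factor. For $U\subset K$, the space $\tilde U=E\otimes_{E^q}E^qU$ has $E$-dimension $\dim_{E^q}E^qU$, and its elements are polynomials in $y$ with coefficients in $EU$. Filter it by the lowest monomial in some monomial order.

Suppose that $\sigma$ monomials occur as lowest monomials in $\tilde R_v$. Then $q^d\le\dim_E\tilde R_v\le\sigma\rho(R_v)$. Multiplying by $1\otimes R_u$, we see that each of these monomials contributes at least $\rho(R_u)$ to the left side of \eqref{e-trace}. Therefore $\rho(R_{k-1})\ge\rho(R_u)/\rho(R_v)$. Let $q\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{A tower of centers}

Fix $m_*$ divisible by all positive integers up to $9\ell d^2J$. There are finitely many down-closed sets $\Gamma\subset\N^r$, $r\le d$, that contain the unit vectors and have at most $h^0(m_*L)$ elements. For each of them let $\xi(\Gamma)$ be the point of $\frac1{m_*}{\rm conv}(\Gamma)$ at which the product of the coordinates is largest. For all large multiples $m$ of $m_*$ and all these $\Gamma$,
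\begin{equation}\label{e-box}
\text{some sum of $m/m_*$ points of $\Gamma$ is coordinatewise $\ge \tfrac m2\xi(\Gamma)$.}
\end{equation}

We construct $G$-equivariant rational fibrations of $X$ whose fibres through a general point $x$ form a chain
$$X_z=F_0\supsetneq F_1\supsetneq\dots\supsetneq F_e=\{x\},\qquad r_i=\dim F_i,$$
together with positive rational numbers $c_0,\dots,c_{e-1}$.

Once $F_i$ is known, fix a sufficiently large and divisible $m_i$. To a basis $s_1,\dots,s_{N_i}$ of $R_{m_i}(F_i)$, with lifts $\tilde s_l$ to $X_z$, attach the formal product of ideals
$$\fa_i=\prod_l\big((\tilde s_l)+I_{F_i}\big)^{1/(m_iN_i)}.$$
Put $\fa_{<a}=\prod_{i<a}\fa_i^{c_i}$. We require the following, where $X_z$ counts as an lc center.
\begin{itemize}
\item[(i)] For every choice of bases, $(X_z,\fa_{<a})$ is lc at $x$.
\item[(ii)] For some choice, $F_a$ is an lc center. For every choice, all lc centers through $x$ contain $F_a$.
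\end{itemize}
A valuation $v$ filters $R_{m_i}(F_i)$ by $s\mapsto v((\tilde s)+I_{F_i})$, and $v(\fa_i)$ is largest when the basis is adapted to this filtration. Recall that any two filtrations of a vector space have a common adapted basis.

Assume (i) and (ii) for $a$, with $r_a>0$. Let $c_a$ be the infimum, over all choices of bases, of the lc threshold of $\fa_a$ with respect to $(X_z,\fa_{<a})$ at $x$. The points $x$ and the bases vary in a family of finite type, which we stratify so that it has simultaneous log resolutions. So the infimum is attained, rational, and constant for general $x$. It is positive by (ii), because $\fa_a$ is cosupported on a proper subset of $F_a$. This gives (i) for $a+1$, and for some choice there is an lc center through $x$ properly contained in $F_a$.

Suppose that $v$ and $v'$ are lc places of $\fa_{<a+1}$ for two choices of bases, with centers through $x$. By (i), both are lc places for bases adapted to $v$ and $v'$. Components of intersections of lc centers are lc centers \cite[Proposition 1.5]{Kaw}. Hence, among all choices, there is a smallest lc center $F_{a+1}(x)$ through $x$. It depends constructibly on $x$.

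If $x'$ is general in $F_{a+1}(x)$, then $F_{a+1}(x')\subset F_{a+1}(x)$, and both have the same dimension. So these centers are the fibres of a rational fibration. It is $G$-equivariant, as it depends only on the integers $m_i$. This completes the construction.

\begin{lem}\label{l-small}
Let $a<e$. Put $r=r_a$, $\theta_a=r\sum_{i\le a}c_i/r_i$ and $\xi=\xi(\nu(R_{m_*}(F_a)))$. Then $c_a\le2\ell r$ and
$$\prod_{l=1}^r\max(1,\theta_a\xi_l)\le C^r.$$
\end{lem}

\begin{proof}
\emph{Step 1: a flag of lc places.}
Consider divisors $E_1,\dots,E_h$ on a birational model of $X_z$ which, near the generic point of a component $T$ of their intersection, have simple normal crossings and contain the exceptional locus. They define a lexicographic valuation $w$ with values in $\mathbb{Z}^h$. Let $A$ be the vector of their log discrepancies over $X_z$. Testing the monomial valuations with weights $(1,\eta,\eta^2,\dots)$, for small $\eta$, shows that $w(\fa)\le A$ lexicographically if $(X_z,\fa)$ is lc at the image of $T$. If equality holds, the image of each stratum $E_1\cap\dots\cap E_l$ containing $T$ is an lc center.

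We claim that such data exist for which $T$ dominates $F_a$, each $F_i$ with $i\le a$ is dominated by one of these strata, and $w(\fa_{<a})=A$ for bases adapted to $w$.

For $a=0$ take $h=0$. Given the data for $a-1$, choose bases adapted both to their valuation and to an lc place with center $F_a$. Then $F_1,\dots,F_a$ are all lc centers of one pair. Replace the ideals by general divisors and take a dlt modification near $x$. By \cite[Theorem 4.40]{Kol}, every lc stratum dominating $F_i$ contains an lc stratum dominating $F_{i+1}$. A chain of such strata proves the claim.

\emph{Step 2: the discrepancy inequality.}
Take a general point of $T$. We may assume that its image is $x$. Choose local coordinates there in three groups: equations of the $E_l$; functions restricting on $T$ to the pullbacks of the coordinates $z-z(x)$ of $F_a$; and the rest. Order monomials first by $w$, then by the exponent $y\in\N^r$ of the second group as in Section \ref{ss-nu}, and then by the third group.

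For $i\le a$, the lowest exponent of a lift defines a valuation on $\bigoplus_kR_k(F_i)$. Indeed, elements of $I_{F_i}$ have larger $w$-value than any function not vanishing on $F_i$. Let $\Gamma_i$ be the set of the $N_i$ values on $R_{m_i}(F_i)$, and let $\bar y_i$ be the average of $|y|=\sum y_l$ over $\Gamma_i$.

Choose bases adapted to these valuations. Then $w(\fa_{<a+1})=A$. Apply (i) to the monomial valuation with weights $(1,\dots,\eta^{h-1})$ on the first group of coordinates, $\eta^h$ on the second and $0$ on the third. We obtain
\begin{equation}\label{e-disc}
\sum_{i\le a}c_i\,\bar y_i/m_i\le r.
\end{equation}
As $\ell L$ is very ample, every $y$ with $|y|\le m_a/\ell$ occurs in $\Gamma_a$. So $\bar y_a\ge m_a/(2\ell)$, and $c_a\le 2\ell r$.

\emph{Step 3: estimating $\bar y_i$.}
Let $I=\{l:\theta_a\xi_l\ge1\}$. We may assume that $b=|I|>0$. Let $\gamma$ be the geometric mean of the $\xi_l$ with $l\in I$, and let ${\rm pr}$ be the projection that forgets the entries $y_l$ with $l\in I$. Fix $i\le a$ and put $m'=m_ib/r_i$.

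A lift of a non-zero element of $R_{m'}(F_a)$ has value $(0,y,0)$. By \eqref{e-box} and down-closedness, at least $(m'\gamma/2)^b$ of these $y$ are supported on $I$. Hence
$$|{\rm pr}\,\Gamma_i|\,(m'\gamma/2)^b\le\dim R_{m_i+m'}(F_i)\le2\exp(b)\,|\Gamma_i|.$$
The last inequality holds for large $m_i$, because $(1+b/r_i)^{r_i}\le\exp(b)$.

An $\N$-valued random variable with mean $\mu$ has entropy at most $1+\log(1+\mu)$. Subadditivity of entropy, for the uniform measure on $\Gamma_i$, therefore gives
$$|\Gamma_i|\le|{\rm pr}\,\Gamma_i|\,\exp(b)\,(1+\bar y_i/b)^b.$$
Together these yield $1+\bar y_i/b\ge m'\gamma/30$, that is,
$$\frac{\bar y_i}{m_i}\ge\frac{b^2\gamma}{30r_i}-\frac b{m_i}.$$
Since $c_i\le2\ell d$ and the $m_i$ are large, \eqref{e-disc} gives $\theta_a\gamma\le60(r/b)^2$. The product in the statement is $(\theta_a\gamma)^b\le 60^b(r/b)^{2b}\le C^r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-fibre}]
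Put $\tau=\sum c_i\le2\ell d^2$ and $t=\lceil4\tau\rceil$. The ideals in $\fa_i$ are generated at $x$ by sections of $m_iL$. Their general members give a divisor as in Lemma \ref{l-frob}. That lemma with $k=1$ shows $\tau\ge1/3$, so $t\le7\tau$.

The lemma also gives $\dim R_{kt}(F)\ge(2k)^{\dim F}$ for the general fibre $F$ of any rational fibration of $X_z$. Applied to the Stein factorization of the map defined by $|tL|$, this shows that the map is generically finite. So (1) holds for each $F_a$ with $a<e$.

Choose $a$ for which $\theta=\theta_a$ is largest, and take $F=F_a$. Summation by parts gives
$$\tau=\sum_{i<e}\theta_i\frac{r_i-r_{i+1}}{r_i}\le\theta(1+\log d).$$
Let $P=\frac1{m_*}{\rm conv}\,\nu(R_{m_*}(F))$. By the maximality of $\xi$, we have $P\subset\{y\ge0:\sum y_l/\xi_l\le r\}$. So $P$ is covered by $\binom{2r}r$ boxes with sides $\xi_l$. By Lemma \ref{l-small}, $\theta P$ is covered by $C^r$ unit cubes, and hence $tP$ is covered by $\kappa^r$ unit cubes. For $k\le J$ the integer $kt$ divides $m_*$, so $\nu(S_k)\subset ktP$. This proves (2).
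\end{proof}

\section{Groups acting on the fibres}

\subsection{Layers and counting}\label{ss-layers}
Let $G$ be admissible. After regularizing the action and running a $G$-equivariant MMP (see \cite{PS}), $G$ acts on a $G$-Mori fibre space. Apply Proposition \ref{p-fibre}. The variety $Y$ is rationally connected, so we can repeat this with the image of $G$ in $\Bir(Y)$.

We get a series $1=G_0\subset G_1\subset\dots\subset G$ of normal subgroups. Each \emph{layer} $G_l/G_{l-1}$ acts faithfully on a fibre $F$ and linearly on its ring $\bigoplus S_k$. The dimensions $r$ of these fibres add up to $n$. We take $J$ larger than all the degrees used below; they are bounded in terms of $n$, $\ell$ and $|G|$.

For an abelian subgroup $A$ of a layer, let $\Sigma_k\subset\hat A$ be the set of its weights on $S_k$. Since the ring is a domain,
$$\Sigma_k+\Sigma_{k'}\subset\Sigma_{k+k'},\qquad|\Sigma_k|\le(\kappa k)^r.$$
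The set $\Sigma_k$ is the same for all general fibres. It is therefore invariant under the whole normalizer of $A$ in $G/G_{l-1}$.

From now on $n$ is large, and we fix the degree
$$j=\big\lceil\exp(\Lambda/\sqrt{\log\Lambda})\big\rceil .$$
Thus $\log\kappa=o(\log j)$ and $\log j=o(\Lambda)$.

For $0\ne V\subset S_j$, let the \emph{defect} $\df V$ be the least number of zero coordinates of a point of $\nu(V)$. By down-closedness, $\nu(V)$ contains a copy of $\{0,1\}^{r-\df V}$. So $\dim V^i\ge i^{r-\df V}$, and $\C(V)$ has transcendence degree at least $r-\df V$. A cube of side $j$ contains at most $2^rj^{r-\df V}$ points of $\nu(V)$. Hence
\begin{equation}\label{e-def}
\df V\le\frac{\log(j^r/\dim V)}{\log j}+o(r).
\end{equation}

\begin{lem}\label{l-count}
Let $H$ be a subgroup of a layer, and $V\subset S_j$ an eigenspace of $H$. Put $Q(i)=(2\kappa j)^r\,i^{\df V}$.
\begin{enumerate}
\item If $H$ is abelian, it has at most $Q(i)$ weights on $S_{ij}$.
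\item Assume that $H$ is faithful on $S_j$. Let $H=H_0\supset\dots\supset H_u$ be a chain in which $H_{l+1}$ is the centralizer in $H_l$ of some $g_l\in H$, and $\sum|H_l:H_{l+1}|\le i$. Then $|H:H_u|\le Q(i)^2$.
\item Let $V'\subset S_{2j}$ be an eigenspace such that $H$ is faithful on the algebraic closure of $\C(V')$ in $\C(F)$. Then $|H|\le(8\kappa j)^r(\df V)!$.
\item If $H$ acts trivially on $S_j$, then $\log|H|=o(r\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Multiplying by $V^i$, each weight on $S_{ij}$ gives a weight space of $S_{2ij}$ of dimension at least $i^{r-\df V}$. Now use $\dim S_{2ij}\le(2\kappa ij)^r$.

(2) Let $\bar S_k$ be the complex conjugate of $S_k$. The ring $\bigoplus S_k\otimes\bar S_k$ is a domain; call its fraction field $K$. An invariant Hermitian form identifies $S_j\otimes\bar S_j$ with ${\rm End}(S_j)$, on which $H$ acts by conjugation. The ratio $\phi_l=g_l/{\rm id}\in K$ has stabilizer $H_{l+1}$ in $H_l$, so it generates $K^{H_{l+1}}$ over $K^{H_l}$.

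The monomials $\prod\phi_l^{a_l}$ with $0\le a_l<|H_l:H_{l+1}|$ thus give $|H:H_u|$ elements of $S_{ij}\otimes\bar S_{ij}$ that are linearly independent over $K^H$. Multiply them by the invariants $V^i\otimes\bar V^i$ and count dimensions as in (1).

(3) Let $E=\C(VV')$ have transcendence degree $r-b$, so that $b\le\df V$. The set $\nu(VV')$ contains $\{0,1\}^{r-\df V}$ and $\df V-b$ further unit vectors. Hence
$$\dim(VV')^{2i}\ge i^{r-b}/(\df V-b)!.$$
Choose $s_0,\dots,s_b\in S_1$ whose ratios $u_l=s_l/s_0$ are algebraically independent over $E$. The group $H$ fixes $E$ and is faithful on its algebraic closure in $\C(F)$, so $[\C(F):E(u)]\ge|H|$. A general ratio from $S_\ell$ is a primitive element of this extension. So for $i=\ell|H|$, the space $S_i$ contains $|H|$ elements that are linearly independent over $E(u)$.

Multiply these by the monomials of degree $i$ in the $s_l$ and by a basis of $(VV')^{2i}$. We get at least $|H|\,i^r/(\df V)!$ independent elements of $S_{(6j+2)i}$. This proves (3).

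(4) Apply (3) and \eqref{e-def} with $V=S_j$ and $V'=S_j^2$.
\end{proof}

\subsection{Solvable groups}

\begin{lem}\label{l-abelian}
Let $A$ be an abelian subgroup of a layer, and $W\subset{\rm Aut}(A)$ an abelian group preserving all $\Sigma_k$. If $A$ is a direct sum of $s\le n^2$ irreducible $W$-modules, then
$$\log|W|\le o(r\Lambda)+Cs\sqrt{\log\Lambda}.$$
\end{lem}

\begin{proof}
Write $A=\bigoplus B_i$. As $W$ is abelian, the stabilizer of a weight depends only on the set of $i$ for which it is non-zero on $B_i$.

We build a chain $W=W_0\supset W_1\supset\cdots$. Let $A_l$ be the sum of those $B_i$ on which $W_l$ acts non-trivially. A \emph{move} consists in choosing $\mu\in\Sigma_j$ that is non-zero on $A_l$, and taking for $W_{l+1}$ its stabilizer in $W_l$. Then $A_{l+1}\subsetneq A_l$. Let $P_l$ be the set of elements of $\Sigma_j|_{A_l}$ that vanish on $A_{l+1}$. It contains the $W_l$-orbit of $\mu|_{A_l}$, so $|P_l|\ge|W_l:W_{l+1}|$.

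Lift each $P_l$ to $\Sigma_j$. A sum of one lift for each $l$ determines its terms, starting from the last. Thus for $t<u$,
\begin{equation}\label{e-moves}
\prod_{t\le l<u}|P_l|\le\big|\Sigma_{(u-t)j}|_{A_t}\big|.
\end{equation}

First make moves with $|P_l|\ge2^r$ for as long as possible, say $t$ of them. If $t>0$, then \eqref{e-moves} gives $2^{rt}\le(\kappa tj)^r$. So $t\le C\log j$ and $\log|W:W_t|=o(r\Lambda)$.

At this point at most $2^r$ elements of $\Sigma_j|_{A_t}$ have any given support. So $A_t$ has an eigenspace $V\subset S_j$ of dimension at least $2^{-r-s}j^r$. By \eqref{e-def}, $\df V\le s/\log j+o(r)$.

Next make arbitrary moves until none is possible, ending at $W_u$ with $u-t\le s$. By \eqref{e-moves} and Lemma \ref{l-count}(1),
$$\log|W_t:W_u|\le o(r\Lambda)+Cs\Lambda/\log j.$$
Finally, $A_u$ acts trivially on $S_j$. The group $W_u$ is faithful on $A_u$, and its image in each ${\rm Aut}(B_i)$ has order less than $|B_i|$. So $|W_u|\le|A_u|$, and Lemma \ref{l-count}(4) applies.
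\end{proof}

\begin{prop}\label{p-solv}
If $G$ is admissible and solvable, then $\log|G:\Fit(G)|=o(n\Lambda)$.
\end{prop}

\begin{proof}
Let $W=G/\Fit(G)$ and let $\Phi$ be the Frattini subgroup of $G$. By Gasch\"utz's theorem, $\Fit(G)/\Phi$ is a faithful completely reducible $W$-module. Choose irreducible summands $M_1,M_2,\dots$ whose sum $A$ is faithful, and such that the kernel $N_i$ of $W$ on $M_1\oplus\dots\oplus M_{i-1}$ is non-trivial on $M_i$. Write $|M_i|=p_i^{d_i}$ and $D=\sum d_i$.

Divide $G/\Phi$ by a complementary submodule, and apply Section \ref{ss-layers} to the resulting group. The $M_i$ are pairwise non-isomorphic, so they are distributed among the layers. We claim that
\begin{equation}\label{e-dim}
\sum d_i\log\min(p_i,n)\le Cn\Lambda .
\end{equation}

Work in one layer. The $M_i$ acting trivially on $S_j$ contribute $o(r\Lambda)$ by Lemma \ref{l-count}(4). For each remaining $M_i$, choose $\mu\in\Sigma_j$ that is non-zero on $M_i$. The normal subgroup $N_i$ has no non-zero fixed vector in $\hat M_i$. So there are $g\in N_i$ and $w_1,\dots,w_{d_i}\in W$ such that the $w_l(g\mu-\mu)$ restrict to a basis of $\hat M_i$. The weights
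$$\sum_l\big(a_l\,w_lg\mu+(n-a_l)\,w_l\mu\big)\in\Sigma_{nd_ij},\qquad0\le a_l<\min(p_i,n),$$
agree on the earlier summands and are distinct on $M_i$. Adding them over $i$ gives $\prod\min(p_i,n)^{d_i}\le(\kappa nD'j)^r$, where $D'$ is the sum of these $d_i$. The left side is at least $2^{D'}$, which forces $D'\le n^2$. So the layer contributes at most $Cr\Lambda$, and \eqref{e-dim} follows.

By \eqref{e-rank}, the primes $p_i\le\sqrt\Lambda$ contribute at most $2n\sqrt\Lambda$ to $D$. Together with \eqref{e-dim}, this gives $D\le Cn\Lambda/\log\Lambda$.

By the Fong--Swan theorem, irreducible modular representations of solvable groups lift to characteristic zero. So $W$ embeds in ${\rm GL}_D(\C)$. A finite solvable subgroup of ${\rm GL}_D(\C)$ has a normal abelian subgroup $W'$ of index at most $C^D$ \cite{Dornhoff}. By Clifford's theorem, $A$ is a sum of at most $D$ irreducible $W'$-modules. Thus $W'$ embeds in the product of its images on the layers of $A$, and Lemma \ref{l-abelian} gives
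$$\log|W|\le CD+o(n\Lambda)+CD\sqrt{\log\Lambda}=o(n\Lambda).\qedhere$$
\end{proof}

\subsection{Groups of Lie type}

\begin{prop}\label{p-lie}
If $G$ is an admissible product of non-abelian, non-alternating simple groups, then $\log|G|=o(n\Lambda)$.
\end{prop}

\begin{proof}
There are at most $2n$ factors, so we may discard those of bounded order. Each remaining factor $T$ is of Lie type. It contains the additive group $M$ of $a\times a$ matrices over some $\mathbb{F}_q$, with $|T|\le|M|^C$, in one of two ways.
\begin{itemize}
\item If $T$ is classical of large rank, a Levi subgroup contains a central quotient of ${\rm SL}_{2a}(q)$, with $a\ge2$ comparable to the rank. Take the upper right block. Its normalizer induces the action of ${\rm SL}_a\times{\rm SL}_a$.
\item If the rank is bounded, take $a=1$ and $q$ large. Use a root subgroup of ${\rm (P)SL}_2(q)\subset T$, or the center of a Sylow $2$-subgroup if $T$ is a Suzuki group. Its normalizer induces multiplication by all non-zero squares.
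\end{itemize}
Identify $\hat M$ with matrices by the trace form. At most $q^{2a\rho}$ matrices have rank $\rho$. If $O_1,\dots,O_t$ are orbits of the normalizer containing matrices of ranks $\rho_l$, then
\begin{equation}\label{e-sum}
|O_1+\dots+O_t|\ge q^{ca\min(a,\sum\rho_l)}.
\end{equation}
Indeed, an orbit of rank $\rho$ has at least $q^{ca\rho}$ elements, which suffices if some $\rho_l\ge a/4$. Otherwise each $O_l$ contains all matrices of rank $\rho_l$. A suitable partial sum then contains all matrices of some rank $\rho\ge\min(a/2,\sum\rho_l)$.

Consider a layer with $s$ factors, and let $A=\prod M_i$. It suffices to show that $\log|A|=o((r+s)\Lambda)$. Define the size of a weight $\mu$ on $M_i$ to be $a_i\,{\rm rank}(\mu_i)\log q_i$.

We choose weights in $\Sigma_j$ successively. Call $i$ \emph{saturated} once the ranks on $M_i$ of the chosen weights add up to at least $a_i$. As long as possible, choose a weight whose total size on the unsaturated factors is at least $r$. After $t\geq1$ steps, \eqref{e-sum} gives $ctr\le\log|\Sigma_{tj}|\le r\log(\kappa tj)$. So the process stops with $t\le C\log j$. By \eqref{e-sum} again, the saturated factors contribute $o(r\Lambda)$ to $\log|A|$.

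Let $A'$ be the product of the unsaturated factors. Its weights on $S_j$ have size less than $r$, so their number is at most
$$e^{3r}\prod_i\sum_{\rho\ge0}q_i^{2a_i\rho-3a_i\rho}\le e^{3r}2^s.$$
By \eqref{e-def}, $A'$ has an eigenspace of defect $o(r+s)$. Factors acting trivially on $S_j$ are covered by Lemma \ref{l-count}(4). For each other factor $M_i$ of $A'$, take $a_i$ copies of the orbit of a weight that is non-zero on $M_i$. By \eqref{e-rank} this makes at most $4n^2$ orbits. By \eqref{e-sum}, their sum restricts to at least $\prod|M_i|^c$ weights of $A'$, the product being over these factors. Lemma \ref{l-count}(1) finishes the proof.
\end{proof}

\subsection{Alternating groups}

\begin{prop}\label{p-alt}
Fix $\delta>0$. If $G=\prod A_{m_i}$ is admissible and all $m_i>n^\delta$, then $\log|G|\le(1+o(1))n\Lambda$.
\end{prop}

\begin{proof}
Fix $0<\eta<1$. Consider one layer, let $m$ be the sum of its degrees $m_i$, and put $M=r+m$. The numbers $M$ add up to at most $9n$. So it suffices to show, for this layer, that
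$$\sum m_i\log m_i\le r\Lambda/(1-\eta)+o(M\Lambda).$$

Choose an isotypic component of $S_j$ of dimension at least $2^{-m}j^r$, say of type $\bigotimes\lambda_i$. Write $\dim\lambda_i=j^{e_i}$. Since $\dim S_j\le(\kappa j)^r$, we have $\sum e_i\le(1+o(1))r$. So the factors with $e_i\Lambda>(1-\eta)m_i\log m_i$ satisfy the required bound. We show that the others contribute $o(M\Lambda)$.

\emph{Factors with $\lambda_i$ trivial.}
Our component is an eigenspace of their product, of defect $o(M)$ by \eqref{e-def}. Those acting trivially on $S_j$ are covered by Lemma \ref{l-count}(4). To the product of the rest apply Lemma \ref{l-count}(2), taking for the $g_l$ a maximal set of disjoint $3$-cycles. Here $i\le(8n)^4$ and $|H_u|\le3^m$, which gives the claim.

\emph{Factors with $\lambda_i$ non-trivial and $e_i\Lambda\le(1-\eta)m_i\log m_i$.}
Let $\Omega=\bigsqcup\Omega_i$ be the set of their letters. For $U\subset\Omega$ write $U_i=U\cap\Omega_i$ and $\Alt(U)=\prod\Alt(U_i)$. Call an index \emph{small} if its logarithm is $o(M\Lambda)$. Apply Lemma \ref{l-young} to each factor and use \eqref{e-def}. For every $\Omega'\subset\Omega$ we get a subgroup $Y(\Omega')$ of small index in $\Alt(\Omega')$, with an eigenspace $V(\Omega')\subset S_j$ such that
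\begin{equation}\label{e-alt}
\df V(\Omega')\le\sum\frac{e_i|\Omega_i'|}{m_i}+o(M)\le\frac{1-\eta}\Lambda\sum|\Omega_i'|\log m_i+o(M).
\end{equation}

Let $U^0$ consist of five letters from each $\Omega_i$, so that $|U^0|=o(M)$. The restriction of $\lambda_i$ to $A_5\times A_{m_i-5}$ has a constituent that is non-trivial on $A_5$. Apply Lemma \ref{l-young} to its second factor. This gives a subgroup $Y^0$ of small index in $\Alt(\Omega)$, with an eigenspace $V^0\subset S_j$ on which each of these groups $A_5$ acts non-trivially. Being perfect, each of them acts non-trivially on $\C(V^0)$. Put $Y=Y^0\cap Y(\Omega)$.

For $U\supset U^0$, let $V_U\subset S_{2j}$ be the span of the $\Alt(U)$-translates of $V^0\,V(\Omega)$. Let $E_U$ be the algebraic closure of $\C(V_U)$ in $\C(F)$. The group $Y\cap\Alt(\Omega\setminus U)$ commutes with $\Alt(U)$, so it has $V_U$ as an eigenspace.

Start from $U^0$ and add one letter at a time, for as long as some letter enlarges $E_U$. Each step raises the transcendence degree, which is initially at least $r-\df V(\Omega)$. Since $\log m_i\le\Lambda$, \eqref{e-alt} shows that we stop at a set $U$ whose complement $\Omega'$ satisfies
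\begin{equation}\label{e-left}
|\Omega'|\ge\eta|\Omega|-o(M).
\end{equation}
Now $E_U=E_{U\cup\{a\}}$ for every letter $a$. So $E_U$ is stable under all the groups $\Alt(U\cup\{a\})$, and these generate $\Alt(\Omega)$. The action of $\Alt(\Omega)$ on $E_U$ is faithful, because $E_U\supset\C(V^0)$.

Apply Lemma \ref{l-count}(3) with $H=Y\cap Y(\Omega')$, $V=V(\Omega')$ and $V'=V_U$. The group $H$ has small index in $\Alt(\Omega')$, and $\log u!\ge u\log m_i-m_i$ for all $u$. With \eqref{e-alt} we get
$$\sum|\Omega_i'|\log m_i\le(1-\eta)\sum|\Omega_i'|\log m_i+o(M\Lambda).$$
As $m_i>n^\delta$, it follows that $|\Omega'|=o(M)$. By \eqref{e-left}, $|\Omega|=o(M)$, as required.
\end{proof}

\section{Bounds for fundamental groups}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
The solvable case is Proposition \ref{p-solv}. In general let $R$ be the solvable radical of $G$. Then $\Fit(G)=\Fit(R)$, so it remains to bound $|G:R|$. Fix a small $\delta>0$. Let $N\supset R$ be the largest normal subgroup of $G$ with no composition factor $A_m$, $m>n^\delta$.

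The socle of $G/N$ is a product of $s\le8n^{1-\delta}$ alternating groups of degree greater than $n^\delta$, and its centralizer is trivial. Its index is therefore at most $2^ss!$. By Proposition \ref{p-alt}, $\log|G:N|\le(1+o(1))n\Lambda$.

The socle of $N/R$ is a product of at most $2n$ non-abelian simple groups $T_i$, again with trivial centralizer. So $|N:R|\le|\Pi|\prod|{\rm Aut}\,T_i|$, where $\Pi$ is the group of permutations induced on the factors. For $b\ge4$, a permutation group of degree $s$ with no alternating composition factor of degree greater than $b$ has order at most $b^{s-1}$ \cite[Corollary 1.5]{Maroti}. Hence $\log|\Pi|\le2\delta n\Lambda$.

Simple groups are generated by two elements, so $|{\rm Aut}\,T_i|\le|T_i|^2$. The alternating $T_i$ thus contribute at most $16\delta n\Lambda$ to $\log|N:R|$, by Section \ref{ss-groups}. The other $T_i$ contribute $o(n\Lambda)$, by Proposition \ref{p-lie}. Altogether
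$$\log|G:\Fit(G)|\le(1+18\delta+o(1))\,n\Lambda,$$
and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
The group $\pi$ is finite by \cite[Theorems 1 and 2]{Braun}. We only need to check that it is admissible. In the global case it acts faithfully on the corresponding Galois cover. This cover is log Fano, hence rationally connected \cite{Zhang}.

In the local case $\pi$ acts faithfully on a klt germ $\tilde x\in(\tilde X,\tilde\Delta)$. As in \cite{Xu}, a Koll\'ar component of $x\in(X,\Delta)$ pulls back to a $\pi$-invariant Koll\'ar component $\tilde E$ over $\tilde x$. It is of Fano type, so it is rationally connected. Since $\pi$ is finite, it acts faithfully on the graded ring of $\mathcal{O}_{\tilde X,\tilde x}$ with respect to ${\rm ord}_{\tilde E}$. The spectrum of this ring is birational to $\tilde E\times\mathbb{A}^1$, which is rationally connected of dimension $n$.
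\end{proof}

\end{document}
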